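\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\proof}{{\it Proof. }}
\newcommand{\sq}{\hfill$\Box$\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}

\begin{document}

\title{Growth and Cohomological Dimension\\ in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Our purpose is to extend Kapovich's inequality between dimension and
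critical exponent, up to an absolute constant, to all symmetric spaces
$X$ of non-compact type. We show that every torsion-free discrete
subgroup $\Gamma$ of the corresponding Lie group satisfies
$\cd\Gamma\le 31r+18\kappa\dim X$.
Here $r$ is the rank of $X$, and $\kappa\in[0,1]$ is the growth rate of
$\Gamma$ as a fraction of that of a cocompact lattice.
Both terms have the best possible order.
No finiteness, Zariski density or injectivity radius hypothesis is made.
\end{abstract}
\bigskip

\noindent
2020 Mathematics Subject Classification: 22E40, 20J06, 53C35.

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite centre and
without compact factors, and let $X=G/K$ be its symmetric space, of rank $r$.
Write $\mu$ for the Cartan projection and $2\rho$ for the sum of the
positive roots, counted with multiplicity.
For a discrete subgroup $\Gamma\subset G$ put
$$
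 \kappa=\kappa(\Gamma)
 =\inf\Big\{s>0:\ \sum_{\gamma\in\Gamma}e^{-s\cdot 2\rho(\mu(\gamma))}<\infty\Big\}.
$$
Thus $0\le\kappa\le1$, and cocompact lattices have $\kappa=1$.
In the language of Quint \cite{quint}, $\kappa$ is the least non-negative
constant for which the growth indicator of $\Gamma$ is at most $2\kappa\rho$.
We shall prove that if $\Gamma$ is torsion-free, then
\begin{equation}\label{main}
 \cd\Gamma\ \le\ 31\,r+18\,\kappa\dim X .
\end{equation}

For real hyperbolic space, Kapovich \cite{kap} proved that the homological
dimension of $\Gamma$, relative to its cusps, is at most one more than its
critical exponent. The other spaces of rank one were treated by Connell,
Farb and McReynolds \cite{cfm}.
The problem of finding such an inequality in higher rank was taken up by
Connell, McReynolds and Wang \cite{cmw1,cmw2}.
Under a hypothesis on the injectivity radius or on a conformal density,
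they bound the dimension by a ``critical index'', and they estimate this
index in degrees comparable with $\dim X$.
Inequality (\ref{main}) gives a bound which is linear in the growth rate,
holds for all discrete torsion-free subgroups, and is uniform in $G$.
Its order is sharp, though its constants are not.

In outline, we apply Morse theory to the logarithm of a Poincar\'e series.
The use of such a potential is due to \cite{cmw1}, and descends from the
barycentre method of Besson, Courtois and Gallot \cite{bcg}.
With a suitable kernel, the Hessian at any point is bounded below by
a quadratic form
$$
 Z\ \longmapsto\ \sum_a\big|[Y_a,Z]\big|^2-s\sum_a\langle Y_a,Z\rangle^2,
$$
where $s$ is slightly larger than $2\kappa$ and we have no information
about the tangent vectors $Y_a$.
The obstacle in higher rank is that the first sum may be very small on a
subspace of large dimension, so that the index cannot be read off from traces.
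We overcome it with an inequality for Hermitian matrices
(Proposition \ref{matrix}).
Examples showing that (\ref{main}) has the right order are in \S2.
The reduction to the quadratic form is made in \S3, and its index is bounded
in \S4. In \S5 we compare with the earlier results, and show that
$\cd\Gamma\le r$ when $\kappa$ is small.

\section{Growth and dimension in examples}

The following examples explain the shape of (\ref{main}).
Nothing in the proofs depends on them.

\paragraph{1. Hyperbolic space.}
If $X$ is real hyperbolic $d$-space and $\delta$ is the usual critical
exponent, then $\kappa=\delta/(d-1)$.
A cocompact lattice in a totally geodesic subspace has $\cd\Gamma=1+\delta$.
A group of translations $\Z^k$ fixing a point at infinity has $\delta=k/2$,
so that $\cd\Gamma=2\delta$.
Hence an absolute bound, valid in the presence of cusps, needs at least
twice Kapovich's coefficient.

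\paragraph{2. Flats.}
A lattice $\Z^r$ in a maximal split torus has polynomial orbit growth.
It therefore has $\kappa=0$ and $\cd\Gamma=r$.
This accounts for the first term of (\ref{main}).

\paragraph{3. Block subgroups.}
Let $G=\SL_n(\R)$ with $n=jk$ and $k\ge2$.
Let $\Gamma$ be a torsion-free cocompact lattice in the block diagonal subgroup
$L=\SL_k(\R)^j\times\R^{j-1}$.
Integration in polar coordinates on $L$ shows that $\kappa$ is the maximum,
over non-constant $h\in\R^n$, of
$$
 \sum_{a<b\ \text{in the same block}}|h_a-h_b|\ \Big/\ \sum_{a<b}|h_a-h_b| .
$$
Decomposing $h$ into level sets, we may assume that its entries are $0$ or $1$.
If there are $u_i$ ones in the $i$-th block and $u$ in all, then
$$
 \sum_i u_i(k-u_i)\le u(n-u)/j,
$$
with equality when every $u_i$ is $1$. Thus $\kappa=1/j$, and
$$
 \cd\Gamma=\frac{n(k+1)}2-1=\frac n2-1+\frac{\kappa n^2}{2}.
$$
For $\SL_n(\R)$ we shall prove the upper bound $2n+4\kappa n^2$.
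These examples show that it is sharp up to a constant factor, from
$\kappa$ of order $1/n$ up to $\kappa=1$.

\section{Notation and preliminary material}

\paragraph{1. The symmetric space.}
Our reference for symmetric spaces is \cite{helgason}.
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with involution $\theta$,
and let $o\in X$ be the base point.
We use the norm $|U|^2=-B(U,\theta U)$ on $\fg$, where $B$ is the Killing form,
and the corresponding metric on $X$.
Any tangent space of $X$ may be identified with $\fp$ by an element of $G$.
Let $\fa\subset\fp$ be a Cartan subspace, identified with its dual,
and let $\fa^+$ be a closed Weyl chamber. We have
$$
 \fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha,
 \qquad n_\alpha=\dim\fp_\alpha,
 \qquad 2\rho=\sum_{\alpha>0}n_\alpha\alpha .
$$
For $Y\in\fa$ and $Z\in\fp$,
\begin{equation}\label{bracket}
 \big|[Y,Z]\big|^2=\sum_{\alpha>0}\alpha(Y)^2|Z_\alpha|^2,
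 \qquad
 |Y|^2=2\sum_{\alpha>0}n_\alpha\alpha(Y)^2 .
\end{equation}

Put $\ell(go,g'o)=2\rho(\mu(g^{-1}g'))$.
The number $e^{\ell(o,go)}$ is the operator norm of $\Ad(g)$ on the exterior
algebra of $\fg$. Hence $\ell$ satisfies the triangle inequality.
It is an invariant metric, bi-Lipschitz to the Riemannian one, and is one
of the Finsler metrics studied in \cite{kl}.

\paragraph{2. A smooth kernel.}
For $x=go$ let $q_x=\Ad(g)\Ad(g)^{T}$, a positive definite operator on $\fg$.
Define
$$
 \phi(x,y)=\tfrac12\log\det(q_x+q_y).
$$
This function is smooth, and it is $G$-invariant because $\det\Ad(g)=1$.
For $H\in\fa$,
\begin{equation}\label{radial}
 \phi(\exp(H)o,o)=\sum_{\alpha>0}n_\alpha\log\big(2\cosh\alpha(H)\big)+{\rm const},
\end{equation}
so $\phi-\ell$ is bounded.
Since $0<(q_x+q_y)^{-1}<q_x^{-1}$, each derivative of $\phi$ with respect to
$x$ is bounded for $x$ in a compact set, uniformly in $y$.

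\begin{lemma}\label{hessian}
Fix $x,y\in X$. Let $Y\in\fp$ be the gradient of $\phi(\cdot,y)$ at $x$,
and let $\Hess\phi$ be its Hessian there.
Then $\Hess\phi$ is positive definite, and
$$
 \Hess\phi(Z,Z)\ge\big|[Y,Z]\big|^2\qquad\text{for all }Z\in\fp .
$$
\end{lemma}

\proof
For the first assertion take $x=o$, and put $z=\ad Z$ and $\Pi=(1+q_y)^{-1}$.
Differentiating $\frac12\log\det(e^{2tz}+q_y)$ twice at $t=0$ gives
$2\tr(\Pi z(1-\Pi)z)$. This is positive for $Z\neq0$, as $0<\Pi<1$.

For the inequality take $y=o$ and $x=\exp(H)o$.
By continuity we may assume that $H$ is interior to $\fa^+$.
The function $\phi(\cdot,o)$ is $K$-invariant, so its gradient is tangent to
the flat $\exp(\fa)o$. By (\ref{radial}),
\begin{equation}\label{gradient}
 Y=\sum_{\beta>0}n_\beta\tanh(\beta(H))\,\beta .
\end{equation}
The Killing fields of $K$ commute with the gradient field.
Along the flat they are spanned by fields of the form $\sinh\alpha(H)$ times
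a parallel field in $\fp_\alpha$.
It follows that the Hessian acts on $\fp_\alpha$ as the scalar
$\alpha(Y)\coth\alpha(H)$. Therefore
\begin{equation}\label{hess}
 \Hess\phi(Z,Z)\ge\sum_{\alpha>0}\alpha(Y)\coth(\alpha(H))\,|Z_\alpha|^2 .
\end{equation}
If the term indexed by $\alpha$ is removed from (\ref{radial}), what remains
is convex and invariant under the reflection in $\alpha$.
Its derivative in the direction $\alpha$ is thus non-negative on $\fa^+$, and
\begin{equation}\label{lower}
 \alpha(Y)\ge n_\alpha|\alpha|^2\tanh\alpha(H)\ge0 .
\end{equation}
On the other hand $2\langle\alpha,\beta\rangle/|\alpha|^2$ is always an integer,
so (\ref{bracket}) gives
$$
 \alpha(Y)\le\sum_{\beta>0}n_\beta|\langle\alpha,\beta\rangle|
 \le\frac{2}{|\alpha|^2}\sum_{\beta>0}n_\beta\langle\alpha,\beta\rangle^2=1 .
$$
Hence $\alpha(Y)\coth\alpha(H)\ge\alpha(Y)^2$.
Now compare (\ref{hess}) with (\ref{bracket}).
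\sq

\paragraph{3. Reduction to linear algebra.}
Let $s>0$. Call a subspace $N\subset\fp$ \emph{$s$-unstable} if there are
finitely many $Y_a\in\fp$ such that, for every non-zero $Z\in N$,
\begin{equation}\label{unstable}
 \sum_a\langle Y_a,Z\rangle^2>0
 \quad\text{and}\quad
 \sum_a\big|[Y_a,Z]\big|^2\le s\sum_a\langle Y_a,Z\rangle^2 .
\end{equation}
Both sums depend only on the tensor $\sum_aY_a\otimes Y_a$.

\begin{proposition}\label{morse}
Let $\Gamma\subset G$ be discrete and torsion-free, and let $s>2\kappa(\Gamma)$.
Then $\Gamma\backslash X$ is homotopy equivalent to a CW complex whose
dimension is at most the largest dimension of an $s$-unstable subspace.
\end{proposition}

\proof
Put
$$
 F(x)=\sum_{\gamma\in\Gamma}e^{-s\phi(x,\gamma o)},\qquad f=-\frac1s\log F .
$$
The series and all its derivatives converge locally uniformly, so $f$ is a
smooth function on the manifold $\Gamma\backslash X$.

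Choose $\kappa'$ with $\kappa<\kappa'<s/2$.
Orbit points at $\ell$-distance at most $u$ from a point $x$ are at distance at
most $2u$ from one another.
Their number is therefore $O(e^{2\kappa'u})$, uniformly in $x$.
Summing over shells, we obtain
$$
 F(x)=O\big(e^{-(s-2\kappa')\,\ell(x,\Gamma o)}\big).
$$
Thus $f$ is proper and bounded below on $\Gamma\backslash X$.

Fix $x$. Let $\phi_\gamma=\phi(\cdot,\gamma o)$, let $Y_\gamma$ be its gradient
at $x$, and let $w_\gamma=e^{-s\phi_\gamma(x)}/F(x)$. Then
\begin{equation}\label{hessf}
 \Hess f(Z,Z)=\sum_\gamma w_\gamma
 \Big(\Hess\phi_\gamma(Z,Z)-s\langle Y_\gamma,Z\rangle^2\Big)+s\,df(Z)^2 .
\end{equation}
The tensor $\sum w_\gamma Y_\gamma\otimes Y_\gamma$ is positive semidefinite,
so it is a finite sum $\sum Y_a\otimes Y_a$.
By (\ref{hessf}) and both parts of Lemma \ref{hessian}, every subspace on which
$\Hess f\le0$ is $s$-unstable.

Let $d$ be the largest dimension of such a subspace, as $x$ varies.
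At each point $\Hess f$ has at least $\dim X-d$ positive eigenvalues.
This condition is open in the strong $C^2$ topology, in which Morse functions
are dense. So there is a proper Morse function on $\Gamma\backslash X$,
bounded below, whose critical points all have index at most $d$.
The manifold is then homotopy equivalent to a CW complex with one $i$-cell
for each critical point of index $i$ \cite[Theorem 3.5]{milnor}.
\sq

\section{Proof of the dimension bound}

\paragraph{1. Hermitian matrices.}
In paragraphs 1--4 we work in the following setting.
Let $V$ be a finite-dimensional complex Hilbert space, and give its
endomorphisms the norm $|U|^2=\tr(UU^*)$.
Let $\fp$ be a real vector space of Hermitian operators on $V$ such that
\begin{itemize}
\item $[Y,[Y,Z]]\in\fp$ for all $Y,Z\in\fp$;
\item every element of $\fp$ has rank at most $m$.
\end{itemize}
Unstable subspaces are defined by (\ref{unstable}), using this norm.
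We write $x\otimes y$ for the operator $Z\mapsto\langle y,Z\rangle x$ on $\fp$.
Given $Y_1,\ldots,Y_J\in\fp$, put
$$
 C=\sum_aY_a\otimes Y_a,\qquad\Delta=\sum_a(\ad Y_a)^2 .
$$
These are positive semidefinite operators on $\fp$, whose quadratic forms are
the two sums in (\ref{unstable}). Note that $\Delta$ is determined by $C$.

The idea of the argument is to regard the $Y_a$ as observables which are
measured weakly and repeatedly.
Then $C$ is the rate at which we learn about $Z$, and $\Delta$ is the rate at
which we disturb it. So every direction in an unstable subspace can be
estimated well. However, no measurement can estimate much more than $m$
directions at once.
The last statement is a variant of the Gill--Massar inequality \cite{gm}.
Our estimator is the Kalman--Bucy filter \cite{kb}, applied to a continuous
measurement in the sense of Belavkin \cite{belavkin}.
We give direct proofs of what is needed.

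\paragraph{2. Measurements.}
Let $\tau$ be the trace on operators on the exterior algebra $\bigwedge V$,
normalized by $\tau(1)=1$.
For $Z\in\fp$ let $\lambda(Z)$ be its extension to $\bigwedge V$ as a
derivation, and put $\pi(Z)=2\lambda(Z)-\tr Z$.
If $Z$ has eigenvalues $z_i$, then those of $\pi(Z)$ are the sums
$\sum\pm z_i$. Hence
\begin{equation}\label{fock}
 \tau(\pi(Z))=0,\qquad\tau(\pi(Z)^2)=|Z|^2,\qquad
 \|\pi(Z)\|_{\rm op}\le\sqrt m\,|Z| .
\end{equation}
For a Hermitian operator $E$ on $\bigwedge V$, define $u(E)\in\fp$ by
$\langle u(E),Z\rangle=\tau(E\pi(Z))$. Put $A_a=\frac12\pi(Y_a)$.
Since $\lambda$ preserves brackets, we have
$[A_a,[A_a,\pi(Z)]]=\pi([Y_a,[Y_a,Z]])$. It follows that
\begin{equation}\label{rules}
\begin{gathered}
 u(1)=0,\qquad u(2A_a)=Y_a,\qquad
 \tau(A_aE+EA_a)=\langle u(E),Y_a\rangle,\\
 u\big([A_a,[A_a,E]]\big)=(\ad Y_a)^2u(E).
\end{gathered}
\end{equation}

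By a \emph{measurement} we mean a finite family of pairs $(E_\omega,x_\omega)$,
in which $x_\omega\in\fp$ and the $E_\omega$ are positive semidefinite
operators on $\bigwedge V$ with sum $1$. Its \emph{moments} are
$$
 R=\sum_\omega x_\omega\otimes u(E_\omega),\qquad
 Q=\sum_\omega\tau(E_\omega)\,x_\omega\otimes x_\omega .
$$

\begin{lemma}\label{gill}
The moments of any measurement satisfy $2\tr R-\tr Q\le m$.
\end{lemma}

\proof
The left side equals $\sum_\omega\tau\big(E_\omega(2\pi(x_\omega)-|x_\omega|^2)\big)$.
By (\ref{fock}) we have $2\pi(x)-|x|^2\le2\sqrt m\,|x|-|x|^2\le m$ as operators.
\sq

\paragraph{3. A flow of measurements.}
Fix $\eta>0$ and put $D=\frac12\Delta+\eta$.

\begin{lemma}\label{flow}
Let $W$ be any operator on $\fp$, and let $b_1,\ldots,b_J\in\fp$.
Let $R(t),Q(t)$ be the solution, with $R(0)=Q(0)=0$, of
\begin{align*}
 \dot R&=-WR-RD+\sum_ab_a\otimes Y_a,\\
 \dot Q&=-WQ-QW^T+\sum_a\big(b_a\otimes b_a+RY_a\otimes b_a+b_a\otimes RY_a\big).
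\end{align*}
Then $2\tr R(t)-\tr Q(t)\le m$ for all $t\ge0$.
\end{lemma}

\proof
Let $h>0$ be small, put $\epsilon=\sqrt{Jh}$, and define Hermitian operators
$$
 M_{a,\pm}=(2J)^{-1/2}\big(\cos\epsilon A_a\pm\sin\epsilon A_a\big).
$$
We have $M_{a,+}^2+M_{a,-}^2=1/J$. For $E\ge0$, Taylor expansion gives
\begin{align*}
 \sum_\pm M_{a,\pm}EM_{a,\pm}&=\frac1JE-\frac h2[A_a,[A_a,E]]+O(h^2\tau(E)),\\
 \epsilon\sum_\pm\pm M_{a,\pm}EM_{a,\pm}&=h(A_aE+EA_a)+O(h^2\tau(E)).
\end{align*}
Here and below the implied constants may depend on $V$, $\eta$, $W$ and the
vectors $Y_a,b_a$.

Given a measurement $(E_\omega,x_\omega)$, put
$\tilde E_\omega=(1-\eta h)E_\omega+\eta h\,\tau(E_\omega)$.
These operators are positive semidefinite and have sum $1$. Moreover
$\tau(\tilde E_\omega)=\tau(E_\omega)$ and $u(\tilde E_\omega)=(1-\eta h)u(E_\omega)$.
We obtain a new measurement, indexed by triples $(\omega,a,\pm)$, from the pairs
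$$
 \Big(M_{a,\pm}\tilde E_\omega M_{a,\pm},\ \ (1-hW)x_\omega\pm\epsilon b_a\Big).
$$
Let $R,Q$ be the old moments and $R',Q'$ the new ones.
The two expansions, together with (\ref{rules}) and $\sum\tilde E_\omega=1$, give
\begin{align*}
 R'&=(1-hW)R(1-hD)+h\sum_ab_a\otimes Y_a,\\
 Q'&=(1-hW)Q(1-hW)^T
   +h\sum_a\big(b_a\otimes b_a+RY_a\otimes b_a+b_a\otimes RY_a\big),
\end{align*}
up to errors of size
$$
 O\Big(h^2\sum_\omega\tau(E_\omega)(1+|x_\omega|^2)\Big)=O\big(h^2(1+\tr Q)\big).
$$
This is one step of Euler's method for our linear system.
Start from the measurement consisting of the single pair $(1,0)$, and make
$\lfloor t/h\rfloor$ steps. By Gronwall's inequality the resulting moments
converge to $R(t),Q(t)$ as $h\to0$. Now apply Lemma \ref{gill}.
\sq

\begin{lemma}\label{riccati}
Suppose $0\le C'\le C$, and let
$$
 T=D^{-1/2}\big(D^{1/2}(D+2C')D^{1/2}\big)^{1/2}D^{-1/2}.
$$
Then $\tr\big((T-1)(T+1)^{-1}\big)\le m$.
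\end{lemma}

\proof
The operator $T$ is positive definite and satisfies $TDT=D+2C'$.
Put $P=2(1+T)^{-1}$ and $S=1-P=(T-1)(T+1)^{-1}$.
Multiplying the equation for $T$ on both sides by $P$, and using $PT=2-P$, we find
\begin{equation}\label{are}
 DS+SD=PC'P .
\end{equation}
Both $C'$ and $C-C'$ are sums of operators $Y\otimes Y$.
So we may choose the $Y_a$ afresh, without changing $C$ or $\Delta$, in such a
way that $C'=\sum_{a\le J'}Y_a\otimes Y_a$.
Apply Lemma \ref{flow} with $W=D+PC'$, taking $b_a=PY_a$ for $a\le J'$ and
$b_a=0$ otherwise. The system becomes
\begin{align*}
 \dot R&=-WR-RD+PC',\\
 \dot Q&=-WQ-QW^T+PC'P+RC'P+PC'R^T .
\end{align*}
By (\ref{are}), $R=Q=S$ is a stationary point. Also by (\ref{are}),
$$
 WP+PW^T=2D+PC'P>0 .
$$
As $P>0$, all eigenvalues of $W$ have positive real part.
The same holds for $D$. Hence $R(t)\to S$, and then $Q(t)\to S$, as $t\to\infty$.
In the limit Lemma \ref{flow} gives $\tr S\le m$.
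\sq

\paragraph{4. Unstable subspaces of matrices.}

\begin{proposition}\label{matrix}
In the setting of paragraph 1, every $t$-unstable subspace of $\fp$ has
dimension at most $(2+t)m$.
\end{proposition}

\proof
Let $N$ be such a subspace, of dimension $d$, and let $C,\Delta$ be formed from
the corresponding $Y_a$. Fix $0<\beta<2/t$.
The form $C$ is positive definite on $N$, and $\Delta\le tC$ there.
So for sufficiently small $\eta$ we have $C\ge\beta D$ as forms on $N$.
By the minimax principle, $D^{-1/2}CD^{-1/2}$ has at least $d$ eigenvalues
which are $\ge\beta$.
Replace $d$ of these by $\beta$, and all remaining eigenvalues by $0$.
This produces an operator $C'$ with $0\le C'\le C$ for which, putting
$\sigma=\sqrt{1+2\beta}$,
$$
 D\le D+2C'\le\sigma^2D,\qquad\det(D+2C')=\sigma^{2d}\det D .
$$
Let $T$ be as in Lemma \ref{riccati}, with eigenvalues $e^{v_i}$.
Evaluating the form $TDT=D+2C'$ on an eigenvector of $T$ shows that
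$0\le v_i\le\log\sigma$. Taking determinants shows that $\sum v_i=d\log\sigma$.
The function $\tanh(v/2)$ is concave for $v\ge0$ and vanishes at $0$, so
$$
 m\ \ge\ \sum_i\tanh\frac{v_i}2
 \ \ge\ \sum_i\frac{v_i}{\log\sigma}\cdot\frac{\sigma-1}{\sigma+1}
 \ =\ d\,\frac{\sigma-1}{\sigma+1}.
$$
Let $\beta\to2/t$, so that $\sigma^2\to1+4/t$. The result follows, since
$$
 \frac{\sigma+1}{\sigma-1}=\frac{(\sigma+1)^2}{\sigma^2-1}
 \le\frac{2(\sigma^2+1)}{\sigma^2-1}\ \longrightarrow\ 2+t .
$$
\sq

\paragraph{5. The simple factors.}
We return to the notation of \S3, so that $|\cdot|$ is again the Killing norm.
Write $\fg=\bigoplus\fg_i$ as a sum of simple ideals, with symmetric spaces
$X_i$ of rank $r_i$.

Suppose $\fg_i$ is classical. Let $V_i$ be its standard complex representation,
with an inner product making $\fp_i$ Hermitian and $\fk_i$ skew-Hermitian.
There is a constant $c_i>0$ such that $\tr_{V_i}(UU^*)=c_i|U|^2$ for $U\in\fg_i$.
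Let $m_i$ be the largest rank on $V_i$ of an element of $\fp_i$.
The values are as follows, where $1\le p\le q$.
$$
\begin{array}{l|c|c|c|c}
 \fg_i & r_i & \dim X_i & m_i & 1/c_i\\ \hline
 \mathfrak{sl}_n(\R) & n-1 & (n-1)(n+2)/2 & n & 2n\\
 \mathfrak{sl}_n(\C) & n-1 & n^2-1 & n & 4n\\
 \mathfrak{sl}_n(\HH) & n-1 & (n-1)(2n+1) & 2n & 4n\\
 \mathfrak{so}(p,q) & p & pq & 2p & p+q-2\\
 \mathfrak{su}(p,q) & p & 2pq & 2p & 2(p+q)\\
 \mathfrak{sp}(p,q) & p & 4pq & 4p & 2(p+q)+2\\
 \mathfrak{sp}_{2n}(\R) & n & n(n+1) & 2n & 2n+2\\
 \mathfrak{sp}_{2n}(\C) & n & n(2n+1) & 2n & 4n+4\\
 \mathfrak{so}_n(\C) & \lfloor n/2\rfloor & n(n-1)/2 & 2\lfloor n/2\rfloor & 2n-4\\
 \mathfrak{so}^*(2n) & \lfloor n/2\rfloor & n(n-1) & 4\lfloor n/2\rfloor & 2n-2
\end{array}
$$
In every row we have
\begin{equation}\label{classical}
 m_i\le4r_i,\qquad m_i/c_i\le\tfrac{32}{5}\dim X_i .
\end{equation}
For the seventeen exceptional factors, the classification
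\cite[Chapter X]{helgason} shows that
\begin{equation}\label{exceptional}
 \dim X_i\le31\,r_i ,
\end{equation}
the extreme case being the complex group $E_8$.

\paragraph{6.}
It remains to put these estimates together.

\begin{theorem}
Let $\Gamma$ be a torsion-free discrete subgroup of $G$, and let
$\kappa=\kappa(\Gamma)$.\\
(i) The manifold $\Gamma\backslash X$ is homotopy equivalent to a CW complex of
dimension at most $31r+18\kappa\dim X$. In particular (\ref{main}) holds.\\
(ii) If $G=\SL_n(\R)$, then the bound may be replaced by $2n+4\kappa n^2$.
\end{theorem}

\proof
(i) Fix $s>2\kappa$, and let $N\subset\fp$ be $s$-unstable, with vectors $Y_a$.
Let $\fp'$ be the sum of the classical $\fp_i$, and put $N'=N\cap\fp'$.
Projecting the $Y_a$ to $\fp'$ does not affect (\ref{unstable}) for $Z\in N'$,
so we assume $Y_a\in\fp'$.
In what follows, sums over $i$ run over the classical factors. Put
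$$
 k_i=\Big\lceil\frac{s}{5c_i}\Big\rceil,\qquad V=\bigoplus_iV_i^{\oplus k_i}.
$$
Then $\fp'$ acts on $V$ as in paragraph 1, with $m=\sum k_im_i$.
We mark the norm and inner product coming from $V$ by a subscript.
For $Z=\sum Z_i\in\fp'$ put $\hat Z=\sum(k_ic_i)^{-1}Z_i$.
For every $Y\in\fp'$ we have
$$
 \langle Y,\hat Z\rangle_V=\langle Y,Z\rangle,\qquad
 \big|[Y,\hat Z]\big|_V^2=\sum_i\frac{|[Y,Z_i]|^2}{k_ic_i}
 \le\frac5s\,\big|[Y,Z]\big|^2 .
$$
Thus $\{\hat Z:Z\in N'\}$ is $5$-unstable for the norm of $V$.
By Proposition \ref{matrix} and (\ref{classical}),
$$
 \dim N'\le7\sum_ik_im_i\le7\sum_im_i+\frac{7s}{5}\sum_i\frac{m_i}{c_i}
 \le28\sum_ir_i+9s\dim X .
$$
The codimension of $N'$ in $N$ is at most the total dimension of the exceptional
factors. So by (\ref{exceptional}),
$$
 \dim N\le31r+9s\dim X .
$$
Since dimensions are integers, we obtain $\dim N\le31r+18\kappa\dim X$ once $s$
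is close enough to $2\kappa$. Now apply Proposition \ref{morse}.
As $X$ is contractible, the resulting complex is a $K(\Gamma,1)$.

(ii) Take $V=\C^n$, for which $|U|^2=2n|U|_V^2$.
An $s$-unstable subspace is then $2ns$-unstable for the norm of $V$, so its
dimension is at most $(2+2ns)n$. We conclude as before.
\sq

\section{Comparison with earlier work}

\paragraph{1.}
The method of \cite{cmw1} bounds the index of a Hessian through its traces on
subspaces. Applied to our function $f$, this gives the following complement to
the theorem. Its constant term is exact, by \S2, but the coefficient of
$\kappa$ is in general much larger.

\begin{proposition}\label{gap}
Let $\nu=\min_{\alpha>0}n_\alpha|\alpha|^2$. Every torsion-free discrete subgroup
$\Gamma\subset G$ satisfies
$$
 \cd\Gamma\le r+2\kappa|2\rho|^2/\nu .
$$
In particular $\cd\Gamma\le r$ whenever $\kappa<\nu/(2|2\rho|^2)$.
\end{proposition}

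\proof
Let $N$ be a subspace of a tangent space on which $\Hess f\le0$.
By (\ref{hess}), (\ref{lower}) and continuity, all but $r$ of the eigenvalues of
each $\Hess\phi_\gamma$ are at least $\nu$.
So its trace on $N$ is at least $\nu(\dim N-r)$.
By (\ref{gradient}) and (\ref{lower}) we have $|Y|^2\le2\rho(Y)$, whence
$|Y_\gamma|\le|2\rho|$. Taking the trace of (\ref{hessf}) on $N$ gives
$$
 \nu(\dim N-r)\le s|2\rho|^2 .
$$
Finish as in Proposition \ref{morse}, and let $s\to2\kappa$.
\sq

For real hyperbolic space this reads $\cd\Gamma\le1+2\delta$.
Kapovich's bound $1+\delta$ is for homological dimension relative to the cusps,
and we saw in \S2 that the factor $2$ cannot be avoided in the absolute case.

\paragraph{2.}
For $\SL_n(\R)$, Proposition \ref{gap} gives $n-1+\kappa n(n^2-1)/3$.
A more careful use of traces does better, but it still falls short of the theorem.
Indeed, far out in a regular direction the eigenvalues of
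$\Hess\phi-s\,d\phi\otimes d\phi$ tend to $-s(n^2-1)/6$ (once),
to $0$ ($n-2$ times), and to $i/n$ ($n-i$ times, for $1\le i<n$).
The sum of the smallest $d$ of these is positive only when $d$ is at least of
order $\sqrt s\,n^2$.
Estimating traces term by term in (\ref{hessf}) therefore yields at best a
bound of order $n+\sqrt\kappa\,n^2$.
When $\kappa$ is of order $1/n$ this is $n^{3/2}$, whereas the theorem gives the
correct order $n$.

\paragraph{3.}
In \cite{cmw1} the bound on homological dimension in higher rank assumes that the
injectivity radius is bounded below, and the bound on cohomological dimension
assumes that the mass of a conformal density grows subexponentially.
We avoid both hypotheses by taking $s>2\kappa$, which makes $f$ proper.
For a broad class of Zariski dense non-lattices in simple groups of higher rank,
\cite{cmw2} bounds the homological dimension by $\dim X-r/8$, and by
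$\frac56\dim X+1$ when the limit cone is regular.
Those estimates remain the stronger ones for groups of fast growth, since
(\ref{main}) says nothing once $\kappa\ge1/18$.
We have not determined the best constants in (\ref{main}).

\end{document}
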